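\documentclass[oneside,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\dv}{div}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Aff}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\BB}{\mathbf B}
\newcommand{\KK}{\mathcal K}
\newcommand{\DD}{\mathcal D}
\newcommand{\II}{\mathcal I}
\newcommand{\TT}{\mathcal T}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}
\newcommand{\cdh}{\mathrm{cdh}}
\newcommand{\et}{\text{\rm\'et}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
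\theoremstyle{definition}
\newtheorem{dfn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}

\begin{document}

\title{Torsors over singular affine varieties and $\Aff^1$-homotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X=\Spec(A)$ be an affine scheme of finite type over a field of characteristic $0$, with arbitrary singularities, and let $G$ be $\GL_n$, $\SL_n$ or $\Sp_{2n}$. We prove that $G$-torsors over $X$ are classified by cdh-local $\Aff^1$-homotopy classes of maps $X\to BG$, together with lifts of their Chern classes to the motivic cohomology of $X$. The non-stable $K_1$-group $K_1^G(A)$ has a similar description. The lifts are controlled by the cdh cohomology of differential forms, and they can be omitted if $A$ is $K_1$-regular. We deduce that, over an algebraically closed field, a vector bundle of rank $\ge\dim X-1$ on $X$ splits off a trivial line bundle if and only if its top Chern class vanishes. For smooth $X$, the classification is due to Morel, Schlichting and Asok--Hoyois--Wendt, and the splitting theorem in corank one to Asok--Bachmann--Hopkins.
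\end{abstract}

\section{Introduction}

Let $k$ be a field of characteristic $0$, let $A$ be a finitely generated commutative $k$-algebra, and put $X=\Spec(A)$. Throughout the paper $G$ is one of the groups $\GL_n$, $\SL_n$, $\Sp_{2n}$. Thus $H^1(A,G)$ is the set of isomorphism classes of projective $A$-modules of rank $n$, of such modules with an orientation, or of symplectic modules of rank $2n$. If the semisimple rank of $G$ is $\ge 2$, the elementary subgroup $E(A)$ is normal in $G(A)$, and we write $K_1^G(A)=G(A)/E(A)$.

If $X$ is smooth, then $H^1(A,G)$ and $K_1^G(A)$ are the sets of $\Aff^1$-homotopy classes of maps from $X$ to $BG$ and to $G$ respectively~\cite{Mo,Sch,AHW1,AHW2,St14}. This affine representability theorem reduces many problems on projective modules to obstruction theory. It rests on the equality $H^1(A[t],G)=H^1(A,G)$, which fails already for a cuspidal curve. T.~Vorst~\cite{Vo} and A.~Stavrova~\cite{St} showed that the equality survives for discrete Hodge algebras, and it was suggested in~\cite{St} that representability should persist in some form for singular algebras. The stable form of this question is well understood: homotopy $K$-theory $KH$ is the cdh sheafification of $K$-theory~\cite{Ha}, and the fibre of $K\to KH$ is computed by differential forms~\cite{CHSW,CHW}.

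We prove the non-stable counterpart of these results for all $X$. Denote by $[X,-]$ the morphisms in the homotopy category of $\Aff^1$-invariant cdh sheaves of spaces on $k$-schemes of finite type. Let $\BB G$ be the image of $BG$ in this category, so that $[X,BG]=\pi_0\BB G(X)$. Let $\ZZ(d)$ be the motivic cohomology of E.~Elmanto and M.~Morrow~\cite{EM}, and let $\ZZ(d)^{\cdh}$ be its cdh sheafification. Put
$$
Z_d=\Omega^\infty\ZZ(d)[2d],\qquad \mathbf Z_d=\Omega^\infty\ZZ(d)^{\cdh}[2d].
$$
Let $\deg G$ be the set $\{1,2,\dots,n\}$, $\{2,\dots,n\}$, or $\{2,4,\dots,2n\}$, for $G=\GL_n$, $\SL_n$, $\Sp_{2n}$ respectively. The Chern classes $c_d$, $d\in\deg G$, give a map from the groupoid $BG(X)$ of $G$-torsors to the homotopy fibre product
$$
\KK G(X)=\BB G(X)\times_{\prod_{d\in\deg G}\mathbf Z_d(X)}\prod_{d\in\deg G}Z_d(X).
$$

\begin{thm}\label{thm:main}
For any affine $k$-scheme $X=\Spec(A)$ of finite type, the map
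$$
H^1(A,G)\to\pi_0\KK G(X)
$$
is a bijection. If the semisimple rank of $G$ is $\ge2$, then $K_1^G(A)\cong\pi_1\KK G(X)$, the base point being the trivial torsor.
\end{thm}

The difference between $\KK G$ and $\BB G$ is of a linear nature. With differential forms taken over $\QQ$, put
$$
\mathcal C_d(X)=\cone\bigl(L\Omega^{<d}_A\to R\Gamma_{\cdh}(X,\Omega^{<d})\bigr),\qquad
\DD_j(X)=\bigoplus_{d\in\deg G}H^{2d-2-j}\bigl(\mathcal C_d(X)\bigr).
$$
For $j\le0$ and $d\ge2$, the summand indexed by $d$ is simply $\mathbb H^{2d-2-j}_{\cdh}(X,\Omega^{<d})$.

\begin{cor}\label{cor:seq}
There is a natural exact sequence
$$
\DD_1(X)\to K_1^G(A)\to[X,G]\to\DD_0(X)\to H^1(A,G)\to[X,BG]\to\DD_{-1}(X),
$$
where the first two terms are omitted if the semisimple rank of $G$ is $\le1$. Moreover, $\DD_0(X)$ acts on $H^1(A,G)$, and its orbits are the fibres of $H^1(A,G)\to[X,BG]$.
\end{cor}

\begin{cor}\label{cor:reg}
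If $A$ is $K_0$-regular, then $H^1(A,G)=[X,BG]$. If $A$ is $K_1$-regular and the semisimple rank of $G$ is $\ge2$, then also $K_1^G(A)=[X,G]$.
\end{cor}

By~\cite{Vo,vdK}, both statements apply if $X$ is \'etale locally isomorphic to the spectrum of a square-free discrete Hodge algebra, for example if $X$ has normal crossings. Theorem~\ref{thm:main} and its corollaries are proved in~\S~\ref{sec:cdh}.

Theorem~\ref{thm:main} makes obstruction theory available on singular varieties. Let $k$ be algebraically closed. M.~P.~Murthy~\cite{Mu} proved that a vector bundle of rank $\dim X$ on a smooth affine variety $X$ splits off a trivial line bundle if its top Chern class vanishes, and A.~Krishna~\cite{Kr} extended this to singular $X$. Murthy's conjecture that the same is true in rank $\dim X-1$ was proved for smooth $X$ in~\cite{AF} in low dimensions, and in~\cite{ABH} in all dimensions in characteristic $0$. In~\S~\ref{sec:split} we remove the smoothness assumption.

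\begin{thm}\label{thm:split}
Let $X$ be an affine scheme of finite type over an algebraically closed field of characteristic $0$, and let $E$ be a vector bundle on $X$ of rank $n\ge\max(1,\dim X-1)$. Then $E\cong E'\oplus\OO_X$ for some $E'$ if and only if $c_n(E)=0$ in $H^{2n}(X,\ZZ(n))$.
\end{thm}

The proof of Theorem~\ref{thm:main} has two steps. First we show that torsors \emph{with prescribed rational Chern classes} are $\Aff^1$-invariant over every affine scheme (\S\S~\ref{sec:rig}--\ref{sec:inv}). Here we adapt the rigidity argument of Suslin and Gabber, in the framed form of~\cite{AD,Dr}, and use a variant of the towers of~\cite{ABH}. Then we combine the method of~\cite{AHW1} with Milnor patching and with blow-ups along two equations to obtain cdh descent (\S~\ref{sec:cdh}). This step is modelled on~\cite{Ha,KST}.

\section{Classifying spaces and Chern classes}\label{sec:prel}

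Schemes are separated and of finite type over $k$, unless they are given as cofiltered limits; functors are extended to such limits by taking colimits. Fibres and fibre products of spaces and spectra are homotopy ones. A sheaf is called $m$-connective if its homotopy sheaves are trivial in degrees $<m$. For a presheaf $F$ we put $\Sing F(T)=|F(T\times\Delta^\bullet)|$.

\begin{lem}\cite[\S 4.2]{AHW1}\label{lem:real}
Let $W_\bullet$ be a simplicial space such that the simplicial set $\pi_0W_\bullet$ is constant. Then geometric realization preserves fibre products over $W_\bullet$. Moreover, $\pi_0|W_\bullet|=\pi_0W_0$, and $\pi_1|W_\bullet|$ is the coequalizer of $\pi_1W_1\rightrightarrows\pi_1W_0$.
\end{lem}

Let $F_G$ be the Morel--Voevodsky localization of $BG$ on smooth schemes. For smooth affine $U$ one has, by~\cite{AHW1,AHW2},
\begin{equation}\label{eq:smooth}
F_G(U)=\Sing BG(U),\qquad \pi_0F_G(U)=H^1(U,G),\qquad\Omega F_G(U)=\Sing G(U).
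\end{equation}
In particular, $BG(U)\to F_G(U)$ has connected fibres. If the semisimple rank of $G$ is $\ge2$, then $\pi_1F_G(U)=K_1^G(U)$ by~\cite[Theorem 1.3]{St14}. The spaces $F_{\SL_n}$ and $F_{\Sp_{2n}}$ are simply connected.

By resolution of singularities, cdh sheaves on all schemes are the same as sheaves on smooth schemes for the induced topology. These sheaves are hypercomplete, and the cdh cohomological dimension of a scheme is bounded by its dimension~\cite{Voe1}. We denote cdh sheafification by $a$. It is left exact, and $aF$ depends only on the restriction of $F$ to smooth affine schemes. We \emph{define} $\BB G=a\Sing BG=aF_G$, and check in~\S~\ref{sec:cdh} that this agrees with the description in the introduction.

We use the following properties of $\ZZ(d)$, see~\cite[Theorem 1.1 and \S 4]{EM}.
\begin{itemize}
\item[(M1)] $\ZZ(d)$ is a finitary Nisnevich sheaf, and $K_\QQ\simeq\bigoplus_d\QQ(d)[2d]$ naturally, where $K$ is non-connective $K$-theory. One has $Z_1=B\Gm$.
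\item[(M2)] $\ZZ(d)^{\cdh}$ is $\Aff^1$-invariant. On smooth schemes both $\ZZ(d)$ and $\ZZ(d)^{\cdh}$ are the usual motivic cohomology.
\item[(M3)] For affine $X$ the fibre of $\ZZ(d)(X)\to\ZZ(d)^{\cdh}(X)$ is $\mathcal C_d(X)[-2]$. In particular, it is rational.
\end{itemize}

Since $G$ is special, $BG$ is the Zariski sheafification of the smooth simplicial scheme $G^\bullet$. Hence the universal Chern classes define maps $c_d\colon BG\to Z_d$ on all schemes. Put
$$
Y_1=B\Gm,\qquad Y_d=\Omega^\infty\QQ(d)[2d]\quad(d\ge2),\qquad Y=\prod_{d\in\deg G}Y_d,\qquad\mathbf Y=aY,
$$
and let $c\colon BG\to Y$ be given by the $c_d$. By (M2) it induces a map $\BB G\to\mathbf Y$, and by (M3) we have
$$
\KK G=\BB G\times_{\mathbf Y}Y.
$$

\section{Henselizations of the affine line}\label{sec:rig}

Let $A=P_0/I$, where $P_0$ is a polynomial ring over $k$. Let $P$ be the henselization of $P_0$ along $I$, and let $Q$ be the henselization of $P[t]$ along $IP[t]$. These are regular Noetherian rings with $P/IP=A$ and $Q/IQ=A[t]$, and $t\mapsto0$ gives a retraction $Q\to P$. Put $S=\Spec(Q)$ and $\bar S=\Spec(A[t])$. For an open $V\subseteq\Spec(P)$, let $V_Q$ be its preimage in $S$.

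\begin{lem}\label{lem:curve}
Let $C\to\Spec(Q[u])$ be an affine \'etale morphism which is an isomorphism over $\bar S$. Let $\Sigma_0,\Sigma_1\subseteq C$ be the sections over $S$ lifting $u=0$ and $u=t$, and let $N\ge1$. After replacing $C$ by an open neighbourhood of $C_{\bar S}$, there are an open immersion of $C$ into a normal projective $S$-scheme $\bar C$ with complement $\partial$, and a rational function $f$ on $\bar C$ invertible near $\partial$, such that
$$
f|_\partial=1,\qquad\dv(f)=\Sigma_0-\Sigma_1+ND,
$$
where the divisor $D$ is principal in a neighbourhood of $C_{\bar S}$.
\end{lem}
\begin{proof}
We can assume that $S$ and $C$ are connected. Let $\tilde C$ be the normalization of $\PP^1_S$ in the function field of $C$. It contains $C$ as an open subscheme. Since $\Sigma_0$ is affine, the maps $H^1(\tilde C,\OO((m-1)\Sigma_0))\to H^1(\tilde C,\OO(m\Sigma_0))$ are surjective. These modules are Noetherian, so the maps are bijective for large $m$. Then $H^0(\tilde C,\OO(m\Sigma_0))$ surjects onto the sections of the trivial bundle $\OO(m\Sigma_0)|_{\Sigma_0}$. This gives a morphism $\phi\colon\tilde C\to\PP^1_S$ with $\phi^{-1}(\infty)=m\Sigma_0$.

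The fibres of $C$ over $\bar S$ are affine lines on which $\phi$ is non-constant, so $\phi$ is quasi-finite along $C_{\bar S}$. Shrink $C$ so that $\phi$ is quasi-finite on $C$, and let $\tilde C\to\bar C\to\PP^1_S$ be the Stein factorization. By Zariski's main theorem $C$ is open in $\bar C$, and $\Sigma_0$ is ample on $\bar C$.

Let $\Pic(\bar C,\partial)$ be the group of line bundles on $\bar C$ trivialized on $\partial$, and let $j\colon C\to\bar C$ be the inclusion. The Kummer sequence gives an exact sequence
$$
H^1_{\et}(\bar C,j_!\mu_N)\to\Pic(\bar C,\partial)\xrightarrow{N}\Pic(\bar C,\partial)\to H^2_{\et}(\bar C,j_!\mu_N).
$$
Since $C_{\bar S}=\Aff^1_{\bar S}$, proper base change and its affine analogue~\cite{Ga} give
$$
H^i_{\et}(\bar C,j_!\mu_N)=H^{i-2}_{\et}(\bar S,\ZZ/N).
$$
For $i=2$ the class of a divisor is its degree. Hence $\OO(\Sigma_1-\Sigma_0)\cong\mathcal L^N$ for some $\mathcal L\in\Pic(\bar C,\partial)$.

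We claim that $\mathcal L$ is trivial on $C_{\bar S}=\Spec(A[t,u])$. It is $N$-torsion there, so it comes from $H^1_{\et}(A[t,u],\mu_N)=H^1_{\et}(A,\mu_N)$. Thus it is enough to restrict to the locus $t=0$ in $\bar S$. Over this locus $\Sigma_0=\Sigma_1$, so $\mathcal L$ becomes an $N$-torsion element of the relative Picard group. That group has no $N$-torsion, by the same Kummer sequence. This proves the claim, and it follows that $\mathcal L$ is trivial near $C_{\bar S}$.

For large $m$ the trivialization of $\mathcal L$ on $\partial$ extends to a section $s$ of $\mathcal L(m\Sigma_0)$. Take $D=\dv(s)-m\Sigma_0$, and let $f$ be the rational function corresponding to $s^N$.
\end{proof}

Let $h=1+\langle-1\rangle\in GW(k)$. For $E\in\mathcal{SH}(k)$ write $E^j=E^{j,0}$.

\begin{thm}\label{thm:rig}
Let $E\in\mathcal{SH}(k)$. Assume that for all $j$ and all smooth $U$, each element of $E^j(U)$ is killed by $nh$ for some $n\ge1$. Then $E^j(V)\to E^j(V_Q)$ is bijective for every open $V\subseteq\Spec(P)$.
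\end{thm}
\begin{proof}
The map is split injective. Any class in $E^j(V_Q)$ comes from some $x\in E^j(V\times_PU)$, where $U\to\Aff^1_P$ is affine, \'etale, and an isomorphism over $A$. Put $C=U\times_PS$, and pull $x$ back to $V\times_PC$. Then $x|_{\Sigma_1}$ is the given class, while $x|_{\Sigma_0}$ comes from $E^j(V)$. Subtracting, we can assume that $x|_{\Sigma_0}=0$, and we have to show that $x|_{\Sigma_1}=0$. Choose $n$ with $nhx=0$. Shrink $C$ so that $\Sigma_0=\dv(u)$ and $\Sigma_1=\dv(u-t)$, and apply Lemma~\ref{lem:curve} with $N=2n$.

Let $Z\subseteq C$ be a closed subset proper over $S$, and let $b$ be a unit on $C\setminus Z$. The class $[b]$ in the stable cohomotopy group $\pi^{1,1}(C\setminus Z)$ has a boundary $\delta[b]\in\pi^{2,1}_Z(C)$. The form $du$ trivializes $\Omega^1_{C/S}$, so $p\colon C\to S$ has a push-forward $p_*$ with proper supports, compatible with base change~\cite{DJK}. Put
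$$
\tau(b)=p_*\bigl(\delta[b]\cdot x\bigr)\in E^j(V_Q).
$$
This class does not change if we enlarge $Z$ or replace $C$ by a neighbourhood of $Z$. It has three further properties.

(a) If $b$ is an equation of $\Sigma_i$, then $\delta[b]$ is a Thom class. Hence $\tau(b)$ equals $x|_{\Sigma_i}$ up to an invertible factor.

(b) One has $\tau(bg^{2n})=\tau(b)$ for any unit $g$ on $C\setminus Z$. Indeed, the relation $[bg^2]=[b]+h[g]$ of Milnor--Witt $K$-theory holds in $\pi^{1,1}(\Gm^2)$ by~\cite{Mo}, and hence for any two units.

(c) One has $\tau(bf)=\tau(b)$. Indeed, assume that $Z$ contains the support of $\dv(f)$. The function $f_\lambda=1+\lambda(f-1)$ equals $1$ on $\partial\times\Aff^1$. Hence it is a unit outside a closed subset of $C\times\Aff^1$ which is proper over $S\times\Aff^1$. So $\tau(bf_\lambda)\in E^j(V_Q\times\Aff^1)=E^j(V_Q)$ is defined, and we specialize it at $\lambda=0,1$.

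In a neighbourhood of $C_{\bar S}$ we have $D=\dv(g)$ and $(u-t)f=wug^{2n}$ for a unit $w$. This neighbourhood contains every closed subset of $C$ that is proper over $S$, since $\bar S$ contains all closed points of $S$. Hence
$$
\tau(u-t)=\tau((u-t)f)=\tau(wu)=0,
$$
and $x|_{\Sigma_1}=0$ by (a).
\end{proof}

\section{Towers of principal fibrations}\label{sec:tower}

Let $\TT_q$ be the category of $q$-effective motivic $S^1$-spectra over $k$, that is, the localizing subcategory generated by $\Gm^{\wedge q}\wedge\Sigma^\infty U_+$ with $U$ smooth. Let $\omega^\infty$ be the forgetful functor from $\mathcal{SH}(k)$ to $S^1$-spectra. We recall the following facts.
\begin{itemize}
\item[(E1)] Motivic localization of $S^1$-spectra preserves connectivity~\cite{Mo}. So does the effective cover $f_q$. The connective objects of $\TT_q$ form the non-negative part of a $t$-structure on $\TT_q$, generated by the objects above~\cite[\S 6]{BY}.
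\item[(E2)] The functor $\omega^\infty$ preserves $q$-effectivity~\cite{Le1}. In particular, $\omega^\infty\ZZ(d)[d]$ and $\omega^\infty\QQ(d)[d]$ are connective objects of $\TT_d$.
\item[(E3)] For $q\ge2$, every object of the heart of $\TT_q$ has the form $\omega^\infty E$, where $E\in\mathcal{SH}(k)$ is $q$-effective and connective~\cite[\S 4.2]{Ba}; see also~\cite{ABH}.
\end{itemize}

\begin{dfn}
Put $k'=k(\sqrt{-1})$. Let $\II_q\subseteq\TT_q$ consist of the objects whose base change to $k'$ is rationally trivial. For a map $f$ of sheaves of spaces, let $C(f)$ be the cofibre of $\Sigma^\infty_+f$ in motivic $S^1$-spectra.
\end{dfn}

Both $\TT_q$ and $\II_q$ are localizing tensor ideals.

\begin{lem}\label{lem:ideal}
Let $\II$ be $\TT_q$ or $\II_q$.

(i) If $E\in\II$ is $1$-connective, then $\Sigma^\infty\Omega^\infty E\in\II$, and the fibre of $\Sigma^\infty\Omega^\infty E\to E$ is $2q$-effective.

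(ii) Let $f\colon\XX\to\XX'$ be a map over a pointed connected sheaf $\mathcal B$, and let $g$ be the induced map of fibres. If $C(g)$ lies in $\II$, or is $m$-connective, then $C(f)$ has the same property.
\end{lem}
\begin{proof}
(i) Apply the Goodwillie tower of $\Sigma^\infty\Omega^\infty$~\cite{AK} sectionwise to the connected cover of $E$, and localize. We obtain maps from $\Sigma^\infty\Omega^\infty E$, with fibres of unbounded connectivity, to finite extensions of the spectra $(E^{\wedge i})_{h\Sigma_i}$, $i\ge1$. The latter lie in $\II$, and are $2q$-effective for $i\ge2$. Each of our subcategories is defined by the vanishing of exact functors that preserve connectivity, namely $\mathrm{id}/f_q$ and rationalized base change to $k'$. Hence they are closed under such approximation.

(ii) By the bar construction, $C(f)$ is the realization of $C(g)\wedge\Sigma^\infty_+(\Omega\mathcal B)^\bullet$.
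\end{proof}

\begin{lem}\label{lem:tower}
Let $f\colon\XX\to\YY$ be a map of pointed simply connected motivic spaces. Assume that $C(f)\in\II_q$ is $m$-connective, $m\ge2$. Then $f$ lifts to a tower of fibre sequences
$$
\YY_{j+1}\to\YY_j\to\Omega^\infty C_j,\qquad\YY_0=\YY,
$$
where $C_j\in\II_q$ is $(m+j)$-connective, and the fibre of $\XX\to\YY_j$ is $(m+j-1)$-connective.
\end{lem}
\begin{proof}
Put $C_0=C(f)$ and $\YY_1=\fib(\YY\to\Omega^\infty C_0)$. It is enough to show that $f_1\colon\XX\to\YY_1$ satisfies the hypotheses with $m+1$ in place of $m$, and to bound the connectivity of the fibre $\Phi$ of $f$.

Let $C^{\rm s}$ be the cofibre of $\Sigma^\infty_+f$ in Nisnevich sheaves of spectra, so that $C_0$ is its localization. Suppose that $\Phi$ is $(r-1)$-connective, $r\ge2$. The Blakers--Massey and Freudenthal theorems, applied to stalks, show that $C^{\rm s}$ is $r$-connective, that $\pi_{r-1}\Phi\to\pi_rC^{\rm s}$ is bijective, and that $\pi_r\Phi\to\pi_{r+1}C^{\rm s}$ is surjective. The sheaves $\pi_{r-1}\Phi$ and $\pi_r\Phi$ are strictly $\Aff^1$-invariant~\cite{Mo}. By (E1) we get $\pi_rC_0=\pi_rC^{\rm s}$, and $\pi_{r+1}C_0$ is the reflection of $\pi_{r+1}C^{\rm s}$ into strictly invariant sheaves. These form an exact abelian subcategory, so $\pi_r\Phi\to\pi_{r+1}C_0$ is surjective too.

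By induction on $r$, the space $\Phi$ is $(m-1)$-connective. The fibre of $f_1$ is $\fib(\Phi\to\Omega^{\infty+1}C_0)$, so it is $m$-connective, and $C(f_1)$ is $(m+1)$-connective. The space $\YY_1$ is simply connected, since $\pi_2\YY\to\pi_2C_0$ is surjective. By Lemma~\ref{lem:ideal}, $C(\YY_1\to\YY)\in\II_q$. Hence $C(f_1)\in\II_q$.
\end{proof}

\begin{lem}\label{lem:layers}
Let $q\ge2$, and let $C\in\II_q$ be $m$-connective.

(i) There is a fibre sequence $C'\to C\to\omega^\infty E$ in $\II_q$, where $C'$ is $(m+1)$-connective and $E\in\mathcal{SH}(k)$ is $q$-effective and $m$-connective.

(ii) In the notation of~\S~\ref{sec:rig}, $C(V)\to C(V_Q)$ is an equivalence.
\end{lem}
\begin{proof}
(i) Truncate $C$ in $\TT_q$ and use (E3). Rationalization and finite \'etale base change are $t$-exact, so the truncations lie in $\II_q$.

(ii) Any $x\in E^j(U)$ becomes torsion over $k'$. If $k'\ne k$, the transfer of $x_{k'}$ is $(\langle2\rangle+\langle-2\rangle)x=hx$. Thus Theorem~\ref{thm:rig} applies to $E$. Iterating (i), we replace $C$ by an arbitrarily connective spectrum. It remains to note that $V$ and $V_Q$ have finite Nisnevich cohomological dimension.
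\end{proof}

\section{Torsors with prescribed Chern classes}\label{sec:inv}

We use the theorem of Asok, Fasel and Hopkins~\cite[\S 5]{AFH}: over a field that is not formally real, for $m\ge2$, the fundamental class
\begin{equation}\label{eq:fund}
\Aff^m\setminus0\to K(\ZZ(m),2m-1)
\end{equation}
is a rational equivalence of motivic spaces.

\begin{lem}\label{lem:cart}
Let $G$ be $\SL_n$ or $\Sp_{2n}$. In the notation of~\S~\ref{sec:rig}, evaluation at $t=0$ induces an equivalence
$$
F_G(V_Q)\simeq F_G(V)\times_{Y(V)}Y(V_Q).
$$
\end{lem}
\begin{proof}
Let $G'$ be $\SL_{n-1}$ or $\Sp_{2n-2}$, and let $m$ be $n$ or $2n$, respectively. There is a fibre sequence $\Aff^m\setminus0\to F_{G'}\to F_G$~\cite{AHW2}. By Lemma~\ref{lem:ideal}(ii) and induction, $\Sigma^\infty F_G\in\TT_2$. By (E2) and Lemma~\ref{lem:ideal}(i), also $\Sigma^\infty Y\in\TT_2$.

The Thom class gives a null-homotopy of $c_m$ on $F_{G'}$. So the Chern classes map our fibre sequence to the sequence $\Omega Y_m\to\prod_{d\in\deg G'}Y_d\to Y$, and the map of fibres is the rationalization of~\eqref{eq:fund}. By induction, $c\colon F_G\to Y$ is an isomorphism on rational homotopy sheaves over $k'$. Hence $C(c)\in\II_2$.

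Apply Lemma~\ref{lem:tower} to $c$. By Lemma~\ref{lem:layers}(ii), $\YY_j(V_Q)\simeq\YY_j(V)\times_{Y(V)}Y(V_Q)$ for all $j$. The claim follows, since the connectivity of $F_G\to\YY_j$ on sections over $V$ and $V_Q$ tends to infinity.
\end{proof}

\begin{dfn}
Let $X$ be affine and $\xi\in Y(X)$. For an $X$-scheme $T$, let $\Psi_\xi(T)$ be the fibre of $c\colon BG(T)\to Y(T)$ over $\xi|_T$.
\end{dfn}

\begin{thm}\label{thm:inv}
For any affine $X$-scheme $T$ one has $\pi_0\Psi_\xi(T)=\pi_0\Psi_\xi(T\times\Aff^1)$.
\end{thm}
\begin{proof}
Write $T=\Spec(A)$, and let $P$, $Q$ be as in~\S~\ref{sec:rig}. For a Henselian pair, restriction to the closed subscheme is bijective on $H^1(-,G)$~\cite{Str}, on $\Pic$ and on $K_0$, and it is surjective on units and on $K_1$. By (M1), it is bijective on $\pi_0Y$ and surjective on $\pi_1Y$. Hence $\xi|_T$ lifts to some $\eta\in Y(P)$, and $\pi_0\Psi_\eta(Q)\to\pi_0\Psi_\xi(A[t])$ is surjective. So it is enough to prove that $\pi_0\Psi_\eta(Q)=\pi_0\Psi_\eta(P)$.

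By~\eqref{eq:smooth}, these sets do not change if $BG$ is replaced by $F_G$. We claim that
$$
\fib_\eta\bigl(F_G(V_Q)\to Y(V_Q)\bigr)\to\fib_\eta\bigl(F_G(V)\to Y(V)\bigr)
$$
is an equivalence for every open $V\subseteq\Spec(P)$. For $\SL_n$ and $\Sp_{2n}$ this is Lemma~\ref{lem:cart}. For $\GL_n$ both sides are Zariski sheaves in $V$, so we can assume that the component of $\eta$ in $B\Gm$ is trivial on $V$. Since $F_{\SL_n}$ is the fibre of $F_{\GL_n}\to B\Gm$, we are then in the case of $\SL_n$.
\end{proof}

The map $c$ induces a homomorphism $G(A)\to\pi_1Y(A)$, which we also denote by $c$.

\begin{lem}\label{lem:K1}
Let the semisimple rank of $G$ be $\ge2$, and let $g\in G(A[t])$ satisfy $g(0)=1$. Then $c(g)=0$ if and only if $g\in E(A[t])$.
\end{lem}
\begin{proof}
An elementary generator is pulled back from a map $\Aff^1_k\to G$ through $1$, so it is killed by $c$. Conversely, let $c(g)=0$. Since $c_1=\det$, we can assume that $G\ne\GL_n$. Lift $g$ to $\tilde g\in G(Q)$ with $\tilde g(0)=1$. The kernel of $K_1(Q)\to K_1(A[t])$ is $1+IQ$, which has weight $1$. Hence $c(\tilde g)=0$. By Lemma~\ref{lem:cart},
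$$
\pi_1F_G(Q)=\pi_1F_G(P)\times\ker\bigl(\pi_1Y(Q)\to\pi_1Y(P)\bigr).
$$
So $\tilde g$ is trivial in $\pi_1F_G(Q)=K_1^G(Q)$.
\end{proof}

\section{Milnor squares and blow-ups}\label{sec:cdh}

Fix an affine $X$ and $\xi\in Y(X)$. In this section all schemes are over $X$. Put $\Psi=\Psi_\xi$ and $H=\Sing\Psi$. By Theorem~\ref{thm:inv}, Lemma~\ref{lem:real} applies to $\Psi(T\times\Delta^\bullet)$ for every affine $T$. Since $\Psi$ is a Nisnevich sheaf, $H$ satisfies affine Nisnevich excision. By~\cite[\S 3.3]{AHW1}, its Zariski sheafification $\tilde H$ is a Nisnevich sheaf that agrees with $H$ on affine schemes. We are going to show that $\tilde H$ is a cdh sheaf.

If $\square$ is a square of schemes with final vertex $T$, and $F$ is a presheaf, we write $F(\square)$ for the fibre product of the values of $F$ at the other three vertices.

\begin{lem}\label{lem:defect}
Let $\square$ be an abstract blow-up square. Assume that for all $m\ge0$ the presheaves $BG$ and $B\Gm$ take $\square\times\Delta^m$ to Cartesian squares, and that the spectrum
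$$
\Gamma_m=\fib\bigl(K(T\times\Delta^m)\to K(\square\times\Delta^m)\bigr)
$$
is $1$-connective. Then $\Psi(T\times\Delta^m)\to\Psi(\square\times\Delta^m)$ is surjective on $\pi_0$, and $H(T)\simeq|\Psi(\square\times\Delta^\bullet)|$.
\end{lem}
\begin{proof}
By (M1), the fibre of $Y(T\times\Delta^m)\to Y(\square\times\Delta^m)$ over $\xi$ is $\Omega^\infty\Gamma'_m$, where $\Gamma'_\bullet$ is a direct summand of $\Gamma_\bullet\otimes\QQ$. Since $BG$ is Cartesian, there is a fibre sequence
$$
\Psi(T\times\Delta^m)\to\Psi(\square\times\Delta^m)\to\Omega^\infty\Gamma'_m.
$$
Its base is connected, which gives the surjectivity. By Lemma~\ref{lem:real} it remains a fibre sequence after realization. Finally, $|\Gamma_\bullet|=0$, since $KH$ satisfies cdh descent~\cite{Ha}.
\end{proof}

A \emph{closed cover square} is the Cartesian square formed by two closed subschemes $T_1,T_2\subseteq T$ that cover $T$ as a set.

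\begin{lem}\label{lem:closed}
(i) The presheaf $\tilde H$ takes nilpotent immersions to equivalences, and closed cover squares to Cartesian squares.

(ii) Let $W\subseteq U$ be a closed subscheme of an affine scheme, and let $x\in\Psi(W)$. Then $\pi_0$ of the fibre of $\Psi(U\times\Delta^m)\to\Psi(W\times\Delta^m)$ over $x$ does not depend on $m$.
\end{lem}
\begin{proof}
(i) We can assume that $T$ is affine. Let $T_0\subseteq T$ be defined by a square-zero ideal $J$, and let $x\in\Psi(T_0)$ have underlying torsor $E_0$. The fibre of $\Psi(T\times\Delta^m)\to\Psi(T_0\times\Delta^m)$ over $x$ is a fibre of the map
$$
B\bigl(\mathrm{ad}(E_0)\otimes J\otimes_k\OO(\Delta^m)\bigr)\to\fib_\xi\bigl(Y(T\times\Delta^m)\to Y(T_0\times\Delta^m)\bigr).
$$
The target is connected, since $K_0$ is nil-invariant and $K_1(T)\to K_1(T_0)$ is surjective. Both sides have contractible realizations, since $\OO(\Delta^\bullet)$ is contractible and $KH$ is nil-invariant. By Lemma~\ref{lem:real}, $H(T)\simeq H(T_0)$.

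For a closed cover we can now assume that $T$ is the scheme-theoretic union of $T_1$ and $T_2$. Then we have a Milnor square. Milnor patching holds for $G$-torsors and line bundles, see e.g.~\cite[\S 3]{St}. The spectra $\Gamma_m$ are $1$-connective by the Mayer--Vietoris sequence of Milnor and Bass. Apply Lemmas~\ref{lem:defect} and~\ref{lem:real}.

(ii) Let $y\in\Psi(U\times\Delta^m)$, and let $\gamma$ be a path from $y|_W$ to $x$. Let $(y_0,\gamma_0)$ be the constant pair obtained by restriction to a vertex. Then $(y,y_0,\gamma_0^{-1}\gamma)$ is a point of $\Psi(\square\times\Delta^m)$, where $\square$ is the Milnor square of the double $U\cup_WU$. By Lemma~\ref{lem:defect} it comes from $\Psi((U\cup_WU)\times\Delta^m)$. By Theorem~\ref{thm:inv} it is then equivalent to its restriction $(y_0,y_0,\mathrm{id})$ to the vertex. So there are a path $\alpha$ from $y$ to $y_0$ and a loop $\beta$ at $y_0$ such that $\beta^{-1}\alpha$ restricts to $\gamma_0^{-1}\gamma$ on $W\times\Delta^m$. Hence $(y,\gamma)$ is equivalent to $(y_0,\gamma_0)$.
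\end{proof}

For $b_1,b_2\in\OO(T)$, let $Z\subseteq T$ be their zero scheme, and let $\tilde T\subseteq\PP^1_T$ be given by $b_1x_2=b_2x_1$. We obtain an abstract blow-up square
\begin{equation}\label{eq:blow}
\begin{array}{ccc}
\PP^1_Z&\longrightarrow&\tilde T\\
\downarrow&&\downarrow{\scriptstyle\pi}\\
Z&\longrightarrow&T.
\end{array}
\end{equation}

\begin{lem}\label{lem:blow}
The presheaf $\tilde H$ takes~\eqref{eq:blow} to a Cartesian square.
\end{lem}
\begin{proof}
By Zariski descent, Lemma~\ref{lem:closed}(i) and Noetherian induction, we can assume that $T$ is affine and integral. If $b_1=b_2=0$, there is nothing to prove. Otherwise $\tilde T$ is a Cartier divisor in $\PP^1_T$. Denote the square by $\square$. We first check the hypotheses of Lemma~\ref{lem:defect}. Replacing $T$ by $T\times\Delta^m$, we can take $m=0$.

The resolution $\OO(-1)\to\OO$ of $\OO_{\tilde T}$ shows that $R\pi_*\OO=\OO$. So pull-back of vector bundles along $\pi$ is fully faithful, and the same holds for $\PP^1_Z\to Z$. Let $E$ be a vector bundle on $\tilde T$ which is trivial on $\PP^1_z$ for each $z\in Z$. The same resolution shows that the derived fibre of $R\pi_*E$ at $z$ is $H^0(\PP^1_z,E)$, placed in degree $0$. Hence $\pi_*E$ is a vector bundle and $\pi^*\pi_*E\cong E$. Orientations and symplectic forms descend by full faithfulness. Thus $BG$ and $B\Gm$ take $\square$ to Cartesian squares.

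Let $Z'$ be the derived zero scheme of $(b_1,b_2)$. Then $\tilde T$ is the derived blow-up of $T$ in $Z'$, so $K(T)=K(\tilde T)\times_{K(\PP^1_{Z'})}K(Z')$ by~\cite{KST,Kh}. The fibre $R$ of $K(Z')\to K(Z)$ is $2$-connective~\cite[\S 2]{KST}. By the projective bundle formula, $\Gamma_0=\fib(R\to R\oplus R)=\Sigma^{-1}R$ is $1$-connective. Lemma~\ref{lem:defect} now gives $H(T)\simeq|\Psi(\square\times\Delta^\bullet)|$.

Let $U_1,U_2$ be the standard affine charts of $\tilde T$, and let $U_{12}$ be their intersection. For $i=1,2,12$ put $W_i=U_i\cap\PP^1_Z$ and
$$
\Theta_{i,m}=\Psi(U_i\times\Delta^m)\times_{\Psi(W_i\times\Delta^m)}\Psi(Z\times\Delta^m).
$$
Then $\Psi(\square\times\Delta^m)=\Theta_{1,m}\times_{\Theta_{12,m}}\Theta_{2,m}$. By Theorem~\ref{thm:inv} for $Z$ and Lemma~\ref{lem:closed}(ii), every point of $\Theta_{12,m}$ is equivalent to a constant one. So $\pi_0\Theta_{12,\bullet}$ is constant. Applying Lemma~\ref{lem:real} twice, we get
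$$
|\Psi(\square\times\Delta^\bullet)|=|\Theta_{1,\bullet}|\times_{|\Theta_{12,\bullet}|}|\Theta_{2,\bullet}|,\qquad
|\Theta_{i,\bullet}|=H(U_i)\times_{H(W_i)}H(Z).
$$
By Zariski descent this fibre product is $\tilde H(\square)$.
\end{proof}

\begin{thm}\label{thm:cdh}
The presheaf $\tilde H$ is a cdh sheaf. In particular, $H(T)\simeq aH(T)$ for every affine $X$-scheme $T$.
\end{thm}
\begin{proof}
Consider the class consisting of the elementary Nisnevich squares, the closed cover squares and the squares~\eqref{eq:blow}. These squares are Cartesian, and in each of them one of the maps to the final vertex is an immersion. The class is stable under base change and under passing to the square of diagonals; for~\eqref{eq:blow} the latter is a closed cover square of $\tilde T\times_T\tilde T$. By Voevodsky's theorem~\cite[Theorem 3.2.5]{AHW1} and Lemmas~\ref{lem:closed} and~\ref{lem:blow}, $\tilde H$ is a sheaf for the topology $\tau$ generated by this class.

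It remains to see that $\tau$ is the cdh topology. By the Raynaud--Gruson theorem, the latter is generated by Nisnevich covers, closed covers, and the covers $\{\mathrm{Bl}_JT,V(J)\}$, where $T$ is affine and $J=(b_1,\dots,b_r)$. Use the squares~\eqref{eq:blow} for all pairs $(b_i,b_j)$, together with their standard charts. We obtain a $\tau$-cover of $T$ on whose members the $b_i$ are totally ordered by divisibility, so that $J$ becomes principal. Refine it by passing to reduced irreducible components. Then $J$ becomes zero or invertible on each member, and the cover refines $\{\mathrm{Bl}_JT,V(J)\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\mathbf Y$ is $\Aff^1$-invariant, there is a map
$$
\Sing\Psi_\xi\to\fib_\xi(\Sing BG\to\mathbf Y).
$$
By (M2) it is an equivalence on smooth $X$-schemes. Hence $aH=\fib_\xi(\BB G\to\mathbf Y)$. By Theorem~\ref{thm:cdh}, the fibre of $\KK G(X)\to Y(X)$ over $\xi$ is therefore $\Sing\Psi_\xi(X)$.

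For smooth affine $X$ this shows that $\BB G(X)=\Sing BG(X)$. So $\BB G\to\BB G(-\times\Aff^1)$ is an equivalence on smooth affine schemes, and hence everywhere. Thus $\BB G$ is indeed the $\Aff^1$-local cdh localization of $BG$. By~\eqref{eq:smooth}, $\Omega\BB G=a\Sing G$ is that of $G$, so $[X,G]=\pi_1\BB G(X)$.

Now let $X$ be any affine scheme. The map $BG(X)\to\KK G(X)$ lies over $Y(X)$, and on fibres it is $\Psi_\xi(X)\to\Sing\Psi_\xi(X)$. By Theorem~\ref{thm:inv} and Lemma~\ref{lem:real}, the latter map has connected fibres. Hence so does the former, and $H^1(A,G)=\pi_0\KK G(X)$.

It also follows that $G(A)\to\pi_1\KK G(X)$ is surjective, and that its kernel is the image of the kernel of $\pi_1\Psi_0(X)\to\pi_1\Sing\Psi_0(X)$. By Lemma~\ref{lem:real}, this image consists of the elements $g(1)$, where $g\in G(A[t])$, $g(0)=1$ and $c(g)=0$. By Lemma~\ref{lem:K1} it equals $E(A)$.
\end{proof}

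\begin{proof}[Proof of Corollary~\ref{cor:seq}]
By (M3) there is a fibre sequence
$$
\KK G(X)\to\BB G(X)\to\Omega^\infty\bigoplus_{d\in\deg G}\mathcal C_d(X)[2d-1].
$$
Take its homotopy exact sequence and apply Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:reg}]
By (M1), (M3) and~\cite{Ha}, $\DD_j(X)$ is a direct summand of $\pi_j\fib(K(X)\to KH(X))\otimes\QQ$. If $A$ is $K_i$-regular, this group vanishes for $j\le i$~\cite{We}. Apply Corollary~\ref{cor:seq}.
\end{proof}

\section{Splitting of vector bundles}\label{sec:split}

In this section $k$ is algebraically closed. A presheaf of spectra on the small \'etale site of $X$ is called \emph{$r$-good} if it is a hypercomplete \'etale sheaf whose homotopy sheaves are torsion and vanish in degrees $<r$. The schemes \'etale over $X$ have bounded \'etale cohomological dimension. Hence $r$-good presheaves are closed under colimits, under extensions, and under approximation with errors whose connectivity on sections tends uniformly to infinity.

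\begin{lem}\label{lem:etale}
Let $q\ge\max(2,\dim X)$, and let $C\in\II_q$ be $m$-connective. Then the restriction of $aC$ to $X_{\et}$ is $(m+q-1)$-good.
\end{lem}
\begin{proof}
Motivic $S^1$-spectra satisfy descent for blow-ups of smooth schemes in smooth centres. So, by resolution of singularities, $aC(U)$ is a finite limit of values of $C$ on smooth schemes of dimension $\le\dim U$. In particular, it commutes with colimits in $C$.

By Lemma~\ref{lem:layers}(i) we can assume that $C=\omega^\infty E$, where $E$ is $q$-effective and $m$-connective. Since $C$ is torsion, it is the colimit of the spectra $\Sigma^{-1}C/N$. So it is enough to show that $a\omega^\infty(E/N)$ is $(m+q)$-good for every $q$-effective $m$-connective $E\in\mathcal{SH}(k)$, torsion or not.

Such $E$ are generated under colimits and extensions by compact ones, so assume that $E$ is compact. By Levine's convergence theorem~\cite{Le2}, in any given degree the homotopy sheaf of $\omega^\infty f_jE$ vanishes on smooth schemes of dimension $\le q$ once $j$ is large. Hence we can replace $E$ by its slices $s_jE$, $j\ge q$. These are $j$-effective $m$-connective motives~\cite{Voe2,Le1}. So they are generated under colimits and extensions by the motives $M(W)(j)[j+m]$ with $W$ smooth.

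For $j\ge\dim U$, the cohomology of $U$ with coefficients in $M(W)(j)/N$ agrees with the \'etale one. Indeed, by resolution of singularities we can assume that $U$ is smooth and that $W$ is smooth and projective. By duality, the claim then concerns the motivic cohomology of $U\times W$ modulo $N$ in weight $\ge\dim(U\times W)$, and this is Suslin's theorem~\cite{Su}. The \'etale realization of $M(W)(j)[j+m]/N$ is a constant $(j+m)$-connective torsion complex, which proves the lemma.
\end{proof}

\begin{lem}\label{lem:euler}
Let $n\ge2$, and let $F'$ be the fibre of $c_n\colon F_{\SL_n}\to K(\ZZ(n),2n)$. Then $F'$ is simply connected, and $C(F_{\SL_{n-1}}\to F')$ is an $n$-connective object of $\II_{n+1}$.
\end{lem}
\begin{proof}
The map $F_{\SL_{n-1}}\to F'$ lies over $F_{\SL_n}$, and on fibres it is the map $g$ of~\eqref{eq:fund} with $m=n$. The source and the target of $g$ are $(n-1)$-connective, and $\pi_{n-1}(g)$ is the surjection $\mathbf K^{MW}_n\to\mathbf K^M_n$~\cite{Mo}. Hence $F'$ is simply connected and $C(g)$ is $n$-connective. By~\cite{AFH}, $C(g)$ is torsion.

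Voevodsky~\cite{Voe2} proved that $C\bigl(S^{2n,n}\to K(\ZZ(n),2n)\bigr)$ is $(n+1)$-effective. By Lemma~\ref{lem:ideal}(i), modulo $\TT_{2n}$ we can replace $\Sigma^\infty K(\ZZ(n),i)$ by $\omega^\infty\ZZ(n)[i]$ for $i=2n-1,\,2n$. Hence $C(g)$ is $(n+1)$-effective as well. Apply Lemma~\ref{lem:ideal}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
The condition is clearly necessary, and the case $n=1$ follows from (M1). Let $n\ge2$ and $c_n(E)=0$. Let $\BB'$ be the fibre of $c_n\colon\BB\GL_n\to\mathbf Z_n$. A null-homotopy of $c_n(E)$ lifts the class of $E$ in $\KK\GL_n(X)$ to a point $(e,z)$ of
$$
\fib\bigl(\KK\GL_n(X)\to Z_n(X)\bigr)=\BB'(X)\times_{\prod_{d<n}\mathbf Z_d(X)}\prod_{d<n}Z_d(X).
$$
It is enough to lift $e$ to $\BB\GL_{n-1}(X)$. Indeed, then $(e,z)$ lifts to $\KK\GL_{n-1}(X)$. By Theorem~\ref{thm:main} for $\GL_{n-1}$, this lift is the class of a bundle $E'$, and by Theorem~\ref{thm:main} for $\GL_n$ we have $E\cong E'\oplus\OO_X$.

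For $U$ \'etale over $X$, let $\Lambda(U)$ be the space of lifts of $e|_U$. This is a Zariski sheaf. Over an open subset on which $\det E$ is trivial, $\Lambda$ is a fibre of $aF_{\SL_{n-1}}\to aF'$. Apply Lemmas~\ref{lem:euler} and~\ref{lem:tower}, and then the left exact functor $a$. We see that over this subset $\Lambda$ is the limit of a tower whose successive fibres are spaces of paths in $\Omega^\infty aC_j$, where $C_j\in\II_{n+1}$ is $(n+j)$-connective. Since $\dim X\le n+1$, Lemma~\ref{lem:etale} shows that $aC_j$ is $(2n+j)$-good.

Hence $\Lambda$ is a $(2n-1)$-connective hypercomplete \'etale sheaf with torsion homotopy sheaves. This property is Zariski local, so it holds on all of $X$. The obstructions to a global section of $\Lambda$ lie in the groups $H^{i+1}_{\et}(X,\pi_i\Lambda)$ with $i\ge2n-1$. They vanish by Artin's theorem, because $X$ is affine and $\dim X\le n+1<2n$.
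\end{proof}

\begin{rem}
Our results are limited to special groups and to characteristic $0$. The proof of Theorem~\ref{thm:inv} uses that the lift of a torsor from $A[t]$ to the regular ring $Q$ is Zariski locally trivial, which is automatic only for special groups. Characteristic $0$ is used for resolution of singularities, and in Lemma~\ref{lem:curve}, where every $N$ has to be invertible. We do not prove an analogue of Theorem~\ref{thm:main} for other isotropic reductive groups.
\end{rem}

\end{document}
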